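\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\def\bC{\mathbb C}\def\bR{\mathbb R}\def\bQ{\mathbb Q}\def\bZ{\mathbb Z}
\def\bF{\mathbb F}\def\bH{\mathbb H}\def\bP{\mathbb P}
\def\cO{\mathcal O}\def\cH{\mathcal H}\def\cM{\mathcal M}\def\cN{\mathcal N}
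\def\cZ{\mathcal Z}\def\cT{\mathcal T}\def\cB{\mathcal B}\def\cE{\mathcal E}
\def\fg{\mathfrak g}\def\fb{\mathfrak b}\def\fs{\mathfrak s}
\def\fp{\mathfrak p}\def\fl{\mathfrak l}\def\fd{\mathfrak d}
\def\dd{\mathrm d}

\begin{document}

\title[Gonality of curves on Hilbert modular varieties]{Polynomial growth of gonality for curves on Hilbert modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a curve on a Hilbert modular variety which lies on no proper modular subvariety has gonality at least a fixed positive power of the volume of the variety. The constants depend only on the degree of the totally real field. They are uniform in the field and in the congruence subgroup, and the result also holds for quaternionic quotients. It follows that an abelian variety with real multiplication over a complex function field has endomorphism discriminant, Galois index and torsion bounded by a polynomial in the gonality. It also follows that, with finitely many exceptions, every rational or elliptic curve on a Hilbert modular surface is a Hirzebruch--Zagier curve or a resolution curve.
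\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a totally real field of degree $n$, and let $Q$ be a quaternion algebra over $K$ which is split at a non-empty set $\Sigma$ of real places. An arithmetic lattice $\Gamma$ attached to $Q$ acts on $\bH^\Sigma$, and the quotient $X_\Gamma$ is a quasi-projective variety. When $Q=M_2(K)$ it is a Hilbert modular variety, and if moreover $n\ge2$, then $\Gamma$ is a congruence subgroup by Serre's theorem~\cite{Serre}. We ask how simple a curve on $X_\Gamma$ can be when the covolume $\vol(\Gamma)$ is large. We measure a curve $Z$ by its gonality $\gon(Z)$, the least degree of a non-constant rational function on it.

For modular curves, Thompson~\cite{Thompson} proved that the genus tends to infinity, and Cox--Parry~\cite{CoxParry} bounded the level in terms of the genus. Zograf~\cite{Zograf} and Abramovich~\cite{Abramovich} showed that the gonality is linear in the volume. Zhao~\cite{Zhao} recently extended the cusp estimate of Cox--Parry to all number fields. He deduced that non-rational Hilbert modular surfaces of large normal level contain no $(-1)$-curve, and he observed that this fails without normality.

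In higher dimension there is an evident obstruction. Quaternion algebras over subfields of $K$ give \emph{modular subvarieties} of $X_\Gamma$ (see \S\ref{sec:full}), and these can stay small while $X_\Gamma$ grows. For instance, the diagonal is a rational curve on $\SL_2(\cO_K)\backslash\bH^n$ for every $K$. We call a curve \emph{generic} if it lies on no proper modular subvariety. Hodge generic curves are generic. Our main result says that there is no other obstruction, even at polynomial scale.

\begin{mainthm}\label{thmA}
There are constants $c,\delta>0$, depending only on $n$, such that, for all $K$ and $Q$ as above, every congruence lattice $\Gamma$, and every generic irreducible algebraic curve $Z\subset X_\Gamma$,
\[
\gon(Z)\ge c\,\vol(\Gamma)^{\delta}.
\]
More generally, every irreducible algebraic curve $Z\subset X_\Gamma$ lies on a modular subvariety, possibly $X_\Gamma$ itself, whose lattice has covolume at most $(\gon(Z)/c)^{1/\delta}$.
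\end{mainthm}

The curve may pass through cusps and elliptic points arbitrarily often. A power is the correct order of growth, since the preimages of a fixed curve in congruence covers have gonality $O(\vol(\Gamma))$. Our exponent is very small, and we do not determine the optimal one.

In terms of moduli, Theorem~\ref{thmA} gives function field analogues of Coleman's conjecture and of Serre's uniformity problem for real multiplication.

\begin{mainthm}\label{thmB}
There is a constant $C$, depending only on $n$, with the following property. Let $k$ be the function field of a complex curve of gonality $d$. Let $A/k$ be a non-isotrivial abelian variety of dimension $n$ such that $\End(A)\otimes\bQ=\End(A_{\bar k})\otimes\bQ$ is a totally real field $K$ of degree $n$. Let $\mathcal L$ be the $\cO_K$-module spanned by the homology lattice of $A$. Then
\[
|\disc\End(A)|,\qquad
\bigl[\SL_{\cO_K}(\mathcal L\otimes\widehat\bZ):\text{image of }\operatorname{Gal}(\bar k/k)\bigr],\qquad
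\#A(k)_{\rm tors}
\]
are all at most $(2d)^C$.
\end{mainthm}

Let us compare with earlier work. Hwang--To~\cite{HT06} bounded full level structures over function fields. Bakker--Tsimerman~\cite{BT18} treated the covers $X_1(\mathfrak n)$ of Hilbert modular varieties: they bounded $\mathfrak n$ in terms of the genus, uniformly in $K$, and in terms of the gonality, ineffectively and for fixed $K$. Torsion on arbitrary traceless abelian varieties was bounded by Looper--Yap~\cite{LooperYap}. The explicit bounds of Gao--Gu~\cite{GaoGu} and Huang~\cite{Huang} are polynomial in the genus, but the bounds obtained from them in terms of the gonality are superexponential. These results concern particular level structures, and they do not bound the field $K$.

For growing $K$, Rousseau--Touzet~\cite{RT} proved the Green--Griffiths--Lang conjecture for all but finitely many Hilbert modular varieties of each dimension, without identifying the exceptional locus. Li~\cite{Li} studied curves of bounded genus on certain compact Shimura surfaces. Persistent modular curves already appear in Bakker--Tsimerman's proof of the geometric Frey--Mazur conjecture~\cite{BT16}.

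We now explain the proof. To $\Gamma$ we attach a Lie lattice $\fs\subset Q$ with discriminant $D(\Gamma)$. A group-theoretic argument, in the spirit of \cite{CoxParry,FL,Zhao} but independent of their results, bounds $\vol(\Gamma)$ by a power of $D(\Gamma)$. This reduces Theorem~\ref{thmA} to the following statement, which needs no congruence hypothesis.

\begin{mainthm}\label{thmC}
There is a constant $C$, depending only on $n$, such that $D(\Gamma)\le(2\gon(Z))^C$ for every arithmetic lattice $\Gamma$ and every generic curve $Z\subset X_\Gamma$.
\end{mainthm}

The proof of Theorem~\ref{thmC} has two halves. First, a map of degree $d$ to $\bP^1$ produces test functions of small energy and small support, as in Li--Yau~\cite{LiYau}, Korevaar~\cite{Korevaar} and Grigor'yan--Netrusov--Yau~\cite{GNY}. Such functions cannot exist where the K\"ahler form has a bounded primitive, by the argument of Donnelly--Fefferman~\cite{DF}. We deduce that, along a definite part of the curve, the loops of length $O(\log d)$ generate non-elementary groups. If one of these groups is Zariski dense, we are done.

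Otherwise the curve stays near small modular subvarieties, or near their totally geodesic non-holomorphic analogues. The logarithm of the distance to these is subharmonic, and its flux grows as one moves away from them. This idea comes from Hwang--To~\cite{HT02} and Bakker--Tsimerman~\cite{BT16}. Two difficulties have to be overcome at polynomial cost. The flux might be tiny because the curve hardly moves in one factor of $\bH^\Sigma$, and we exclude this by stretching that factor (Corollary~\ref{cor:short}(b)). The flux might also escape into the cusps, where the tubular neighbourhoods are no longer embedded, and we control this by a convexity estimate (Lemma~\ref{lem:wall}).

Here is an application to the minimal model problem for Hilbert modular surfaces, see \cite[Chapter~VII]{VDG}. We write $\widetilde X_\Gamma$ for Hirzebruch's resolution of the Baily--Borel compactification.

\begin{mainthm}\label{thmD}
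Let $K$ range over all real quadratic fields, and $\Gamma$ over all arithmetic lattices attached to $M_2(K)$. Outside finitely many conjugacy classes in $\PSL_2(\bR)^2$, every curve of geometric genus at most one on $\widetilde X_\Gamma$ is a resolution curve or a Hirzebruch--Zagier curve. In particular $\widetilde X_\Gamma$ is not ruled, and its minimal model is obtained by contracting only curves of these two kinds.
\end{mainthm}

\subsubsection*{Plan}
Section~\ref{sec:I} sets up the lattice $\fs$, the cusps and the modular subvarieties. Section~\ref{sec:II} proves Theorem~\ref{thmC}. Section~\ref{sec:global} contains the group theory and the proofs of Theorems~\ref{thmA} and~\ref{thmB}. Theorem~\ref{thmD} is proved in the appendix.

\subsubsection*{Notations}
Unless stated otherwise, $C$ is a positive constant depending only on $n$, which may change from line to line. Numbered constants are fixed. The parameters $d,T,S$ are always at least $2$, so multiplicative constants can be absorbed in their powers. We put $t_+=\max(t,0)$.

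\section{Geometric estimates I: preparation}\label{sec:I}

\subsection{Setup}\label{sec:setup}

Fix isomorphisms $Q_\sigma\simeq M_2(\bR)$ for $\sigma\in\Sigma$. Put $\cH=\bH^\Sigma$, with the product of the metrics of curvature $-1$. Let $Q^1$ and $Q_+^*$ be the groups of elements whose reduced norm is one and totally positive, respectively.

An \emph{arithmetic lattice} is a subgroup $\Gamma\subset Q_+^*/K^*$ commensurable with the image of $\cM^1=\cM\cap Q^1$, where $\cM$ is a maximal order. Let $\Gamma^1\subset Q^1$ be the inverse image of $\Gamma$. It is commensurable with $\cM^1$, so it spans an order, and we choose $\cM$ with $\Gamma^1\subset\cM^1$. We call $\Gamma$ a \emph{congruence lattice} if $\Gamma^1$ contains a principal congruence subgroup of $\cM^1$.

Let $\fg\subset Q$ be the space of elements of reduced trace zero, regarded as a Lie algebra of dimension $3n$ over $\bQ$. Put $\cM^0=\cM\cap\fg$ and $\langle x,y\rangle=\operatorname{Tr}_{K/\bQ}\trd(xy)$. Define
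\[
\ell(g)=g^{60}-g^{-60},\qquad
\fs=\text{the Lie ring generated by }\ell(\Gamma^1).
\]
The exponent $60$ is chosen for Proposition~\ref{prop:index}. Then $\fs\subset\cM^0$, and $\fs$ is stable under conjugation by $\Gamma$. By Borel density, $\fs\otimes\bQ$ is a non-zero ideal of the simple algebra $\fg$. Hence $\fs$ is a lattice in $\fg$.

For a subalgebra $\fb\subset\fg$, let $D(\fb)$ be the absolute value of the discriminant of $\langle\,,\rangle$ on $\fb\cap\fs$. Put $D(\Gamma)=D(\fg)$. For $\gamma\in\Gamma$ represented by $g\in Q_+^*$, we write $\ell_\gamma=\ell(g^2/\nrd g)\in\fs$.

Let $\Gamma'$ be the kernel of the action of $\Gamma$ on $\fs/3\fs$. Its index is at most $3^{9n^2}$. If an eigenvalue of an element of $\Gamma'$ on $\fs$ is a root of unity, it equals $1$. In particular $\Gamma'$ is torsion-free, and $X=\Gamma'\backslash\cH$ is a manifold.

\subsection{Norms and cusps}\label{sec:cusps}

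Let $z\in\cH$. For $\sigma\in\Sigma$ choose $g\in\SL_2(\bR)$ with $g\cdot i=z_\sigma$, and let $\|x\|_{z,\sigma}$ be the Euclidean norm of the matrix $g^{-1}x_\sigma g$. At the other real places put $\|x\|_{z,\sigma}^2=2\nrd x_\sigma$. Let $\|x\|_z^2=\sum_\sigma\|x\|_{z,\sigma}^2$. These norms are submultiplicative, and their logarithms are $1$-Lipschitz in $z$. Moreover
\[
|\trd(xy)_\sigma|\le\|x\|_{z,\sigma}\|y\|_{z,\sigma},\qquad
2|\nrd x_\sigma|\le\|x\|_{z,\sigma}^2 .
\]

Let $\cN$ be the set of non-zero nilpotent elements of $\fs$. It is empty unless $Q=M_2(K)$. For $N\in\cN$ put
\[
\eta_\sigma=\|N\|_{z,\sigma}^{-1},\qquad
Y_N=\prod_\sigma\eta_\sigma^{1/n},\qquad
Y=\max\Bigl(1,\ \sup_{N\in\cN}Y_N\Bigr).
\]
In a coordinate in which $N_\sigma=\pm e_{12}$, the function $\eta_\sigma$ is the imaginary part, so it is harmonic.

Reduced traces on $\cM$ are algebraic integers. Therefore, for $x\in\fs$,
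\begin{equation}\label{eq:trace}
\trd(Nx)\ne0\quad\Longrightarrow\quad Y_N(z)^n\le\prod_\sigma\|x\|_{z,\sigma}.
\end{equation}
In particular $Y_NY_{N'}\le1$ if $N'\notin KN$. Thus $\{Y>1\}$ is a disjoint union of horoballs, one for each line $KN$, and on each of them $Y$ is a constant multiple of $Y_N$. We say that $N$ \emph{belongs} to the horoball of $KN$. The function $\log Y$ is $1$-Lipschitz and $\Gamma$-invariant. By reduction theory $Y$ is proper on $X$.

For $z$ in a horoball, move its cusp to $\infty$ and let $\hat z$ be the point obtained by dividing all imaginary parts by $Y(z)$. For other $z$ put $\hat z=z$. In both cases $Y(\hat z)=1$ and $\dist(z,\hat z)\le\sqrt n\log Y(z)$.

\begin{lem}\label{lem:min}
Let $z\in\cH$ and $0\ne x\in\fs$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $\prod_\sigma\|x\|_{z,\sigma}\ge Y(z)^{-n}$. Hence $\|x\|_z\ge1/Y(z)$, and at most $(2T+1)^{3n}$ elements of $\fs$ have norm at most $T/Y(z)$.
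\item If $\|x\|_z<1$, then $x\in\cN$, and $z$ lies in the horoball to which $x$ belongs.
\item The injectivity radius of $X$ at $z$ is at least $1/(CY(z))$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\nrd x\ne0$, then $\prod_\sigma\|x\|_{z,\sigma}\ge1$, because $\nrd x$ is an algebraic integer. Otherwise $x\in\cN$. This gives (a) and (b), the count being a packing argument.

For (c), suppose that $1\ne\gamma\in\Gamma'$ moves $z$ by $r$. Its eigenvalues on $\fs$ have modulus at most $e^r$. If $r$ is small in terms of $n$, they are roots of unity by Kronecker's theorem, hence equal to $1$. So $\gamma$ is represented by $1+N$ with $N$ nilpotent, and $\|N\|_z\le Cr$. Now apply (a) to $\ell(1+N)=120N$.
\end{proof}

\subsection{Full subalgebras and modular subvarieties}\label{sec:full}

We call a $\bQ$-subalgebra $\fb\subset\fg$ \emph{full} if $K\fb=\fg$. Then $\fb_\bR$ surjects onto each simple factor $\fg_\sigma$ of $\fg_\bR$. By Goursat's lemma the real places are partitioned into blocks, and $\fb_\bR$ is a product of diagonally embedded simple algebras, one for each block.

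Let $F=\{\lambda\in K:\lambda\fb\subset\fb\}$. The algebra $F_\bR$ consists of the functions which are constant on blocks. Hence the blocks are the fibres over the real places of the field $F$, and $B=F\oplus\fb$ is a quaternion algebra over $F$. Each block is contained in $\Sigma$ or disjoint from it. If $\fb\ne\fg$, each block has at least two elements.

Choose $m_\sigma\in\PGL_2(\bR)$, for $\sigma\in\Sigma$, so that $m_\sigma x_\sigma m_\sigma^{-1}$ depends only on the block of $\sigma$ for every $x\in\fb$. We call $\zeta_\sigma=m_\sigma z_\sigma$ \emph{adapted coordinates}. Each $\zeta_\sigma$ ranges over the upper or the lower half-plane. For a pair $j=\{\sigma,\sigma'\}\subset\Sigma$ contained in a block, put
\[
u_j=\frac{|\zeta_\sigma-\zeta_{\sigma'}|^2}{|\im\zeta_\sigma\,\im\zeta_{\sigma'}|}.
\]
Put $u_j=0$ for the other pairs, and $u_\fb=\sum_ju_j$. These functions do not depend on the adapted coordinates. If $\fb\subset\fb'$, then $u_{\fb'}\le u_\fb$.

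Let $r_j$ be the hyperbolic distance between $\zeta_\sigma$ and $\zeta_{\sigma'}$, after replacing points of the lower half-plane by their conjugates. Then
\begin{equation}\label{eq:uj}
u_j=4\sinh^2(r_j/2)\qquad\text{or}\qquad u_j=4\cosh^2(r_j/2),
\end{equation}
according as the two half-planes are equal or opposite. Let $\cT_\fb$ be the set where all the $r_j$ vanish. Every $z$ is within distance $C\log(2+u_\fb(z))$ of $\cT_\fb$. At a point of $\cT_\fb$, the space $\fb_\bR$ has a $\|\cdot\|_z$-orthonormal basis with Gram matrix $\operatorname{diag}(\pm1)$. So $D(\fb)\ge1$, and at such a point $\fb\cap\fs$ has covolume $D(\fb)^{1/2}$.

Let $J_z\in\fg_\bR$ be the element whose component at $\sigma\in\Sigma$ is the complex structure on $\bR^2$ defined by $z_\sigma$, and whose other components vanish. Then
\[
\cZ_\fb:=\{u_\fb=0\}=\{z\in\cH:J_z\in\fb_\bR\}.
\]
A \emph{modular subvariety} is the image in $X_\Gamma$ of a non-empty $\cZ_\fb$. Its \emph{lattice} is the stabilizer $\Gamma_\fb$ of $\fb$ in $\Gamma$. For $n=2$ and $Q=M_2(K)$, the proper modular subvarieties are the Hirzebruch--Zagier curves.

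\begin{lem}\label{lem:complexity}
There is a constant $C_1$ such that the following hold for every full $\fb$, every $z\in\cH$ and every $T\ge2$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\fb$ is generated by elements $x\in\fs$ with $\|x\|_z\le T$, then $D(\fb)\le T^C$ and $u_\fb(z)\le T^C$.
\item If $D(\fb)\le T$, $u_\fb(z)\le T$ and $Y(z)>T^{C_1}$, then some $N\in\fb\cap\cN$ belongs to the horoball of $z$ and satisfies $Y(z)\|N\|_z\le T^C$.
\item If $D(\fb)\le T$ and $u_\fb(z)Y(z)^2\le T$, then $\fb$ is spanned by elements $x\in\fs$ with $\|x\|_{\hat z}\le T^C$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Brackets of length at most $3n$ provide a basis $(x_i)$ of $\fb$ in $\fs$ with norms at most $T^C$. Its Gram determinant is a non-zero integer divisible by $D(\fb)$. Hence $D(\fb)\le T^C$, and the dual basis $(x_i^*)$ has norms at most $T^C$. So the projection $x\mapsto\sum_i\langle x,x_i^*\rangle x_i$ onto $\fb_\bR$ has operator norm at most $T^C$. In adapted coordinates this projection is the average over each block, and its $(\sigma',\sigma)$ entry has norm $e^{r_j}/[K:F]$. We conclude by \eqref{eq:uj}.

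(b) Let $N_0\in\cN$ be such that $Y=Y_{N_0}$ on the horoball of $z$. Let $z''\in\cT_\fb$. If all non-zero vectors of $\fb\cap\fs$ have norm at least $1$ at $z''$, Minkowski's second theorem gives a basis of $\fb$ in $\fs$ with norms at most $CD(\fb)^{1/2}$. Since $\fb$ is full, one of these vectors $x$ has $\trd(N_0x)\ne0$. Then $Y_{N_0}(z'')\le CT^{1/2}$ by \eqref{eq:trace}. By Lemma~\ref{lem:min}(b), there is therefore a constant $C'$ with the following property: at every point of $\cT_\fb$ where $Y_{N_0}\ge T^{C'}$, the set $\fb\cap\cN\cap KN_0$ contains a vector of norm less than $1$.

Choose $z'\in\cT_\fb$ within $C\log T$ of $z$. If $C_1$ is large, the property applies at $z'$, so $\fb\cap KN_0\ne0$. We may then choose adapted coordinates in which the cusp is $\infty$. Multiplying all imaginary parts by a common factor preserves $\cT_\fb$, and it preserves $Y_{N_0}\|N\|$ for $N\in KN_0$. Move $z'$ in this way to the height $Y_{N_0}=T^{C'}$ and apply the property there. We get $N$ with $Y_{N_0}\|N\|\le T^{C'}$ at $z'$, hence $Y\|N\|\le T^C$ at $z$.

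(c) We claim that $u_\fb(\hat z)\le T^C$. If $Y(z)\le T^{C_1}$, this follows from $\dist(z,\hat z)\le C\log T$. Otherwise, by (b), there are adapted coordinates with the cusp at $\infty$, and they show that $u_\fb(\hat z)\le Y(z)^2u_\fb(z)\le T$. Thus $\hat z$ is within $C\log T$ of $\cT_\fb$, and $\fb\cap\fs$ has covolume at most $T^C$ at $\hat z$. Its minimum is at least $1$ by Lemma~\ref{lem:min}(a). Minkowski's second theorem concludes.
\end{proof}

\subsection{The curve}\label{sec:curve}

Let $Z\subset X_\Gamma$ be a closed generic irreducible curve. Let $U$ be the normalization of an irreducible component of its preimage in $X$, and let $f:U\to X$ be the resulting proper map. The smooth compactification of $U$ has a non-constant map $\varpi$ to $\bP^1$ of degree at most $d$, where
\[
d=3^{9n^2}\gon(Z).
\]
Functions on $X$ are pulled back to $U$ without change of notation.

On $U$ we write $|\dd\phi|^2=\dd\phi\wedge*\dd\phi$ and $\Delta\phi=\dd*\dd\phi$. These are $2$-forms, and they depend only on the conformal structure. Let $\omega_\sigma$ be the pull-back of the area form of the factor $\sigma$, and put
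\[
\omega=\sum_{\sigma\in\Sigma}\omega_\sigma,\qquad M=\int_U\omega .
\]
By the Schwarz lemma $0<M<\infty$. If $h$ is $L$-Lipschitz on $X$, then $|\dd h|^2\le L^2\omega$. For $y_\sigma=\im z_\sigma$, in any coordinate on $\bH$,
\[
\omega_\sigma=|\dd\log y_\sigma|^2=-\Delta\log y_\sigma .
\]
In a horoball with cusp at $\infty$, put $\omega^\perp=\sum_\sigma|\dd\log y_\sigma-\dd\log Y|^2$. On $\{Y>1\}$ we then have
\begin{equation}\label{eq:Y}
\Delta\log Y=-\omega/n,\qquad n|\dd\log Y|^2=\omega-\omega^\perp .
\end{equation}

The first inequality of the next lemma is a form of the monotonicity in \cite[\S2]{BT18}.

\begin{lem}\label{lem:cusparea}
For $t\ge1$ we have $\int_{Y\ge t}\omega\le M/t$. Moreover $\int_{Y>1}Y\omega^\perp\le M$.
\end{lem}

\begin{proof}
Let $t>1$. Integrate the first identity of \eqref{eq:Y} by parts against $(\min(Y,t)-1)\chi(Y)$, where $\chi$ is a decreasing cutoff equal to $1$ on $[1,t]$. The term containing $\chi'$ is non-positive. Letting $\chi$ increase to $1$, we obtain
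\[
\int_{1<Y<t}(Y-1)\,\omega+(t-1)\int_{Y\ge t}\omega\le\int_{1<Y<t}Y(\omega-\omega^\perp).
\]
Hence $t\int_{Y\ge t}\omega+\int_{1<Y<t}Y\omega^\perp\le M$.
\end{proof}

\section{Geometric estimates II: proofs}\label{sec:II}

\subsection{Short loops from gonality}\label{sec:short}

Fix $\sigma\in\Sigma$ and $\Lambda\ge0$, and multiply the metric tensor of the factor $\sigma$ by $1+\Lambda$. The new area form on $U$ is $\omega^*=\omega+\Lambda\omega_\sigma$. Until the end of the proof of Proposition~\ref{prop:short}, distances and balls refer to the new metric. Its curvature lies in $[-1,0]$, and Lemma~\ref{lem:min}(c) remains true for it. No constant will depend on $\Lambda$.

Let $x\in X$ have a lift $z\in\cH$. We call $x$ \emph{$R$-elementary} if the elements $\ell_\gamma$, for $\gamma\in\Gamma'$ with $\dist(z,\gamma z)\le R$, generate a subalgebra which is not full.

\begin{lem}\label{lem:hardy}
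Let $\phi$ be a Lipschitz function with compact support in $f^{-1}(B(x,R))$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $x$ is $2R$-elementary, then $\int\phi^2\omega\le4n\int|\dd\phi|^2$.
\item If the ball is embedded, then $\int\phi^2\omega^*\le\omega^*\{\phi\ne0\}\cdot\int|\dd\phi|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) A subalgebra which is not full spans a $K$-algebra of dimension at most two, which is solvable. So in each factor the $\ell_\gamma$ have a common eigenvector in $\bC^2$. If $1\ne\gamma\in\Gamma'$, then $\gamma$ has infinite order, so $\ell_\gamma\ne0$ and $\gamma$ is represented in $K+K\ell_\gamma$. Therefore, in each factor, the elements of $\Gamma'$ moving $z$ by at most $2R$ have a common fixed point in $\bH\cup\partial\bH$.

If this point is on the boundary, move it to $\infty$ and take the form $-*\dd\log y$. Otherwise move it to the centre of the disc model and take $-*\dd\log(1-|w|^2)$. In both cases we get an invariant primitive of the original area form, of norm at most $1$ in the original metric. The sum over the factors descends to $B(x,R)$. It gives a form $\alpha$ on the preimage of this ball with $\dd\alpha=\omega$ and $|\alpha|^2\le n\omega$. Now apply Cauchy--Schwarz to $\int\phi^2\omega=-2\int\phi\,\dd\phi\wedge\alpha$.

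(b) Lift $f$ to $\cH$ on the preimage of the ball. For every $z\in\cH$, the new K\"ahler form has a radial primitive of norm at most $\dist(z,\cdot)$. The integral of a primitive over a closed curve does not depend on the primitive. Choosing $z$ on the curve, we bound this integral by the square of the length. By Stokes' formula, every compact subsurface $P$ of the preimage satisfies $\omega^*(P)\le\operatorname{length}(\partial P)^2$. The coarea formula then gives the Sobolev inequality $\|\phi\|_{L^2}\le\|\nabla\phi\|_{L^1}$ for the metric $\omega^*$, and Cauchy--Schwarz concludes.
\end{proof}

\begin{lem}\label{lem:partition}
Let $a_1,\dots,a_q\in X$ and $\kappa>0$. On the set of points within $2/\kappa$ of some $a_i$, there are functions $\chi_1,\dots,\chi_q\ge0$ such that $\sum\chi_i^2=1$ and $\sum\|\nabla\chi_i\|^2\le4\kappa^2$, and such that $\chi_i$ vanishes outside $B(a_i,(3+\log q)/\kappa)$.
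\end{lem}

\begin{proof}
Put $h_i=(e^{-\kappa\dist(\cdot,a_i)}-e^{-3}/q)_+$ and $h=(\sum h_i^2)^{1/2}$. On the given set $h\ge e^{-2}-e^{-3}\ge e^{-3}$. Since $\|\nabla h_i\|\le\kappa(h_i+e^{-3}/q)$, we get $\sum\|\nabla h_i\|^2\le4\kappa^2h^2$. Take $\chi_i=h_i/h$.
\end{proof}

We shall use \cite[Theorem~1.1]{GNY} in the Euclidean plane. It says that, for every finite non-atomic measure $\nu$ on $\bC$ and every $k\ge1$, there are $k$ annuli $\{r_i\le|w-c_i|<R_i\}$, each of measure at least $c_0\nu(\bC)/k$, whose doubles $\{r_i/2\le|w-c_i|<2R_i\}$ are disjoint. Here $c_0>0$ is absolute. Using cutoffs which are piecewise linear in $|w-c_i|$, we get compactly supported Lipschitz functions $\xi_1,\dots,\xi_k:\bC\to[0,1]$ with
\begin{equation}\label{eq:GNY}
\xi_i\xi_{i'}=0\quad(i\ne i'),\qquad
\int|\dd\xi_i|^2\le C,\qquad
\int\xi_i^2\,\dd\nu\ge c_0\nu(\bC)/k .
\end{equation}

\begin{prop}\label{prop:short}
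There is $\epsilon\in(0,1)$, depending only on $n$, with the following property. Let $\theta\in(0,1)$ and $Y_1\ge1$. Let $\phi:U\to[0,1]$ be a Lipschitz function supported in $\{Y\le Y_1\}$, such that
\begin{equation}\label{eq:flat}
\int\phi^2\omega\ge\theta M,\qquad \int|\dd\phi|^2\le\epsilon\int\phi^2\omega,
\end{equation}
and such that $\Lambda\int\phi^2\omega_\sigma\le\int\phi^2\omega$. Then $\phi$ is non-zero at some point whose image is not $(C'\log d)$-elementary, where $C'$ depends only on $n,\theta,Y_1$.
\end{prop}

\begin{proof}
In this proof $C$ depends only on $n$, while $C'$ may also depend on $\epsilon,\theta,Y_1$. Put
\[
\cE(\phi)=\int|\dd\phi|^2+\epsilon\int\phi^2\omega^*,\qquad
\mathcal R(\phi)=\cE(\phi)\Big/\int\phi^2\omega .
\]
By hypothesis $\mathcal R(\phi)\le3\epsilon$. We shrink the support three times, keeping $\mathcal R\le C\epsilon$.

\smallskip\noindent\emph{Step 1: truncation.}
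Let $\phi_1=(\phi-\sqrt\theta/2)_+$ and $m=\int\phi_1^2\omega$. By the triangle inequality in $L^2(\omega)$ we have $m\ge\frac14\int\phi^2\omega\ge\theta M/4$. Hence $\mathcal R(\phi_1)\le12\epsilon$. Also
\[
\omega^*\{\phi_1\ne0\}\le\frac4\theta\int\phi^2\omega^*\le\frac{8M}\theta .
\]

\smallskip\noindent\emph{Step 2: small area.}
Let $k=\lfloor\epsilon m/d\rfloor$. If $k=0$, then $M\le C'd$, and we put $\phi_2=\phi_1$. Otherwise apply \eqref{eq:GNY} to $\nu=\varpi_*(\phi_1^2\omega)$, and consider the $k$ functions $\phi_1\cdot(\xi_i\circ\varpi)$. Since $\int|\dd(\xi_i\circ\varpi)|^2\le Cd$, the sum of the values of $\cE$ on them is at most
\[
2\cE(\phi_1)+Cdk\le C\epsilon m.
\]
The sets where they are non-zero are disjoint. So one of them, $\phi_2$, satisfies both $\cE(\phi_2)\le3C\epsilon m/k$ and $\omega^*\{\phi_2\ne0\}\le24M/(\theta k)$. It also satisfies $\int\phi_2^2\omega\ge c_0m/k$. In both cases
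\[
\mathcal R(\phi_2)\le C\epsilon,\qquad \omega^*\{\phi_2\ne0\}\le C'd .
\]

\smallskip\noindent\emph{Step 3: small diameter.}
We use the localization identity
\begin{equation}\label{eq:IMS}
\sum_i\int|\dd(\chi_i\phi)|^2=\int|\dd\phi|^2+\int\phi^2\sum_i|\dd\chi_i|^2,
\end{equation}
valid when $\sum\chi_i^2=1$ on the support of $\phi$.

By Lemma~\ref{lem:min}(c) there is $r_0\le1/2$, depending on $n$ and $Y_1$, such that the balls of radius $5r_0$ centred in $\{Y\le Y_1\}$ are embedded. Choose a maximal $r_0$-separated set of points $a$ in $\{Y\le Y_1\}$. The balls $B(a,2r_0)$ have multiplicity at most $C$. They carry functions $\vartheta_a$ with $\sum\vartheta_a^2=1$ and $\sum\|\nabla\vartheta_a\|^2\le C/r_0^2$ on $\{Y\le Y_1\}$. Call $a$ \emph{heavy} if
\[
\omega^*\bigl(\{\phi_2\ne0\}\cap f^{-1}B(a,2r_0)\bigr)\ge c_1r_0^2,
\]
where $c_1>0$ is small in terms of $n$. The number $q$ of heavy points is at most $C'd$.

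Let $\rho$ be the distance to the set of heavy points. Put $\kappa=\sqrt\epsilon$ and $\vartheta=\frac\pi2\min(1,(\kappa\rho-1)_+)$. The function $\phi'=\phi_2\sin\vartheta$ vanishes over the heavy balls. Applying Lemma~\ref{lem:hardy}(b) to each $\vartheta_a\phi'$ and using \eqref{eq:IMS}, we get
\[
\int\phi'^2\omega^*\le c_1r_0^2\Bigl(\int|\dd\phi'|^2+Cr_0^{-2}\int\phi'^2\omega^*\Bigr).
\]
So for $c_1$ small, either $\phi'=0$ or $\mathcal R(\phi')\ge1$.

Let $\chi_1,\dots,\chi_q$ be given by Lemma~\ref{lem:partition} for the heavy points. The functions $\sin\vartheta$ and $\chi_i\cos\vartheta$ have squares summing to $1$, and their squared gradients have sum at most $C\epsilon$. By \eqref{eq:IMS}, the values of $\cE$ on their products with $\phi_2$ have sum at most $C\cE(\phi_2)$. Hence one of these products, $\phi_3$, is non-zero and satisfies $\mathcal R(\phi_3)\le C\epsilon$. We fix $\epsilon$ so that $C\epsilon<1/(4n)$. Then $\phi_3\ne\phi'$, so $\phi_3$ is supported over a closed ball of radius $R\le C'\log d$.

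Let $x$ be the image of a point where $\phi_3\ne0$. Then $\phi_3$ is supported over $B(x,3R)$, and $\mathcal R(\phi_3)<1/(4n)$. By Lemma~\ref{lem:hardy}(a), the point $x$ is not $6R$-elementary.
\end{proof}

From now on distances refer to the original metric. Let $\fb(z,T)$ be the subalgebra generated by the elements $x\in\fs$ with $\|x\|_z\le T$.

\begin{cor}\label{cor:short}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is $T_0\in[d,d^C]$ such that the set $E_0\subset X$ of points whose lifts $z$ have $Y(z)\le4$ and $\fb(z,T_0)$ full satisfies $\omega(f^{-1}E_0)\ge M/4$.
\item Let $\phi:U\to[0,1]$ be Lipschitz, supported in $\{Y\le Y_1\}$, and satisfy \eqref{eq:flat}. Then $\int\phi^2\omega_\sigma\ge d^{-C'}M$ for every $\sigma\in\Sigma$, where $C'$ depends only on $n,\theta,Y_1$.
\end{enumerate}
\end{cor}

\begin{proof}
If $\gamma$ moves $z$ by at most $R$, then $\|\ell_\gamma\|_z\le Ce^{CR}$.

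(a) Take $\Lambda=0$, $\theta=1/2$, $\kappa=\sqrt{\epsilon/2}$ and $Y_1=4e^{1/\kappa}$. Let $R=C'\log d$ be given by Proposition~\ref{prop:short}. Let $W$ be the set of points which are not $R$-elementary or have $Y\ge Y_1$, and put $\phi=\min(1,\kappa\dist(\cdot,W))$. Then $\int|\dd\phi|^2\le\epsilon M/2$, and $\phi$ vanishes on $W$. So the proposition forces $\int\phi^2\omega<M/2$. Thus the points at distance less than $1/\kappa$ from $W$ carry area at least $M/2$.

By Lemma~\ref{lem:cusparea}, those among them with $Y<4$ carry area at least $M/4$. Each of these is within $1/\kappa$ of a point of $W$ with $Y<Y_1$, which is not $R$-elementary. So it lies in $E_0$ for a suitable $T_0\le d^C$.

(b) Let $R=C'\log d$ be given by Proposition~\ref{prop:short}, and recall that it does not depend on $\Lambda$. We claim that, if $\Lambda$ is a sufficiently large power of $d$, every point with $Y\le Y_1$ is $R$-elementary for the stretched metric.

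Indeed, an element $\gamma$ which moves $z$ by at most $R$ in that metric moves $z_\sigma$ by at most $R/\sqrt\Lambda$ in the original one. Hence $(\ell_\gamma)_\sigma$ has bounded norm and lies within $CR/\sqrt\Lambda$ of the line $\bR(J_z)_\sigma$. The bracket $x$ of two such elements $\ell_\gamma$ therefore satisfies
\[
\prod_{\sigma'}\|x\|_{z,\sigma'}\le Ce^{CR}/\sqrt\Lambda<Y_1^{-n}.
\]
By Lemma~\ref{lem:min}(a) we get $x=0$. So these elements commute, which proves the claim. The proposition now forces $\Lambda\int\phi^2\omega_\sigma>\int\phi^2\omega\ge\theta M$.
\end{proof}

\subsection{A convexity estimate in the cusps}

For $N\in\cN$ and a pair $j=\{\sigma,\sigma'\}$, let $h_{N,j}=\eta_\sigma-\eta_{\sigma'}$, with the notation of \S\ref{sec:cusps}. Its sign will not matter. Given $T\ge2$ and $Y_0>4T$, put
\[
\Omega_{N,j}=\{Y\ge Y_0,\ \ Y\|N\|\le T,\ \ |h_{N,j}|\le TY_0\}\subset\cH .
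\]
Sums over $N\in\cN$ will be $\Gamma$-invariant, so they define functions and forms on $U$.

\begin{lem}\label{lem:wall}
For every pair $j$,
\[
\int_U\sum_{N\in\cN}\mathbf 1_{\Omega_{N,j}}|\dd h_{N,j}|^2\le T^CY_0M .
\]
\end{lem}

\begin{proof}
Fix a smooth function $\chi_0:\bR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $Y_2>Y_0$ and $N\in\cN$, put $h=h_{N,j}$ and
\[
\chi=\chi_0(Y\|N\|/T)\,\chi_0(Y_0/Y)\,\chi_0(Y/Y_2).
\]
On the support of $\chi$ we have $\|N\|<1$. So this support lies in the horoball of $N$, and $\chi$ is a smooth function of the $\eta_\sigma$. There we have $\eta_\sigma\ge Y/(2T)$ and $\prod_\sigma\eta_\sigma\le Y^n$, hence $\eta_\sigma\le T^CY$.

Since the $\eta_\sigma$ are harmonic, a smooth function $\Phi$ of them satisfies
\[
\Delta\Phi=\sum_{\sigma,\sigma'}\eta_\sigma\eta_{\sigma'}\frac{\partial^2\Phi}{\partial\eta_\sigma\partial\eta_{\sigma'}}\;\dd\log\eta_\sigma\wedge*\dd\log\eta_{\sigma'} .
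\]
It follows that $|\Delta\chi|\le C\omega$ and $|\Delta(\chi h)|\le T^CY\omega$. On $\{Y_0<Y<Y_2\}$ the function $\chi h$ is homogeneous of degree one, so its Hessian kills the radial direction. There we may replace each $\dd\log\eta_\sigma$ by $\dd\log\eta_\sigma-\dd\log Y$, and we get the better bound $|\Delta(\chi h)|\le T^CY\omega^\perp$.

Put $L=TY_0$ and $\rho(h)=(L^2+h^2)^{1/2}$. Then
\[
\Delta(\chi\rho)=\chi\rho''|\dd h|^2+\rho'\,\Delta(\chi h)+(\rho-h\rho')\,\Delta\chi .
\]
We have $|\rho'|\le1$, $0\le\rho-h\rho'\le L$ and $\rho''\ge0$, with $\rho''\ge1/(3L)$ for $|h|\le L$.

Now sum over $N$. At most $T^C$ terms are non-zero at any point, by Lemma~\ref{lem:min}(a). The sum $\sum_N\chi\rho$ has compact support on $U$, so its Laplacian has integral zero. Therefore
\[
\frac1{3L}\int\sum_N\mathbf 1_{\Omega_{N,j}}\chi|\dd h|^2
\le T^C\Bigl(\int_{Y>1}Y\omega^\perp+\int_{Y\in I}Y\omega+L\int_{Y\ge Y_0/2}\omega\Bigr),
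\]
where $I=[Y_0/2,Y_0]\cup[Y_2,2Y_2]$. By Lemma~\ref{lem:cusparea} the right-hand side is at most $T^CM$. Let $Y_2\to\infty$.
\end{proof}

\subsection{The flux estimate}\label{sec:flux}

Fix a smooth convex function $\lambda$ with $\lambda(t)=0$ for $t\le0$ and $\lambda(t)=t-1$ for $t\ge2$. Thus $t-1\le\lambda(t)\le t_+$ and $0\le\lambda'\le1$. Given $S\ge2$ and $Y_0>1$, define for each full $\fb$
\[
v_\fb=u_\fb\,e^{2\lambda(\log(Y/Y_0))},\qquad I_\fb=\{v_\fb\le S\}\subset\cH .
\]
On $I_\fb$ we have
\begin{equation}\label{eq:island}
u_\fb\le S,\qquad u_\fb Y^2\le e^2SY_0^2 .
\end{equation}

Let $\cB$ be a $\Gamma$-stable set of full subalgebras $\fb\ne\fg$ with $D(\fb)\le S$. Assume that the sets $I_\fb$, $\fb\in\cB$, are \emph{pairwise disjoint}. They form a locally finite family by Lemma~\ref{lem:complexity}(c). On their union we get $\Gamma$-invariant functions $u$, $v$, $u_j$, which we regard as functions on a subset of $U$.

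Since $Z$ is generic, $u$ has only isolated zeros on $U$. Put $p_j=u_j/u$, and $\omega_j=\omega_\sigma+\omega_{\sigma'}$ for $j=\{\sigma,\sigma'\}$. After cancelling the common zeros of the holomorphic functions $\zeta_\sigma-\zeta_{\sigma'}$, we see that $\sqrt{p_j}$ is locally Lipschitz. Each $\log u_j$ which is not identically $-\infty$ is subharmonic, with Laplacian $\omega_j$ away from the zeros of $u_j$. Hence $\mu:=\Delta\log u$ is a positive measure on $\{v<S\}$. Differentiating $\log\sum_je^{\log u_j}$ twice gives
\begin{equation}\label{eq:mu}
\mu\ge\sum_jp_j\omega_j+4\sum_j|\dd\sqrt{p_j}|^2 .
\end{equation}

\begin{prop}\label{prop:flux}
There are constants $\delta_0\in(0,1]$ and $C_2\ge1$, depending only on $n$, with the following property. Suppose that $Y_0=S^{C_2}$, and let $T\ge2$ satisfy $(T/S)^{\delta_0}\le1/2$. Then
\[
\mu\{v\le T\}\le C(T/S)^{\delta_0}M .
\]
\end{prop}

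\begin{proof}
Put $\psi=\log v$ and $\Omega=\{T<v<S\}$. We first estimate $|\dd\psi|^2$ on $\Omega$.

\smallskip\noindent\emph{Step 1: the region $Y\le Y_0$.}
Here $\psi=\log u$ and $u\ge1$. By \eqref{eq:uj} we have $|\dd u_j|^2\le Cu_j(1+u_j)\omega_j$. Hence
\begin{equation}\label{eq:shallow}
|\dd\psi|^2\le C\sum_jp_j\omega_j\le C_3\min(\mu,\omega)\qquad\text{on }\Omega\cap\{Y\le Y_0\}.
\end{equation}
We take $C_3\ge1$ and $\delta_0=1/(2C_3)$.

\smallskip\noindent\emph{Step 2: the region $Y>Y_0$.}
In this step the constants $C$ do not depend on $C_2$. Assume $C_2\ge C_1$, and consider a point of $\Omega\cap\{Y>Y_0\}$ whose lift lies in $I_\fb$. By Lemma~\ref{lem:complexity}(b) there is $N\in\fb\cap\cN$ with $Y\|N\|\le S^C$. Choose adapted coordinates in which $N=e_{12}$ in every factor. Then
\[
|\im\zeta_\sigma|=\eta_\sigma\in[S^{-C}Y,S^CY],\qquad
(Y_0/Y)^2\le u\le e^2S(Y_0/Y)^2 .
\]

Let $j=\{\sigma,\sigma'\}$ be contained in a block. If the two half-planes are opposite, then $|\dd u_j|^2\le Cu_j^2\omega$ by \eqref{eq:uj}. If they are equal, put $w=\zeta_\sigma-\zeta_{\sigma'}$. This is a holomorphic function with imaginary part $\pm h_{N,j}$, and $u_j=|w|^2/(\eta_\sigma\eta_{\sigma'})$. Hence $|h_{N,j}|\le|w|\le S^CY_0$, and
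\[
\frac{|\dd u_j|^2}{u^2}\le\frac{C|\dd h_{N,j}|^2}{u\,\eta_\sigma\eta_{\sigma'}}+C\omega
\le\frac{S^C}{Y_0^2}|\dd h_{N,j}|^2+C\omega .
\]
Apply Lemma~\ref{lem:wall}, with $S^C$ in place of $T$, and Lemma~\ref{lem:cusparea}. For $C_2$ large we obtain
\begin{equation}\label{eq:deep}
\int_{\Omega\cap\{Y>Y_0\}}|\dd\psi|^2\le\frac{S^CM}{Y_0}\le\frac MS .
\end{equation}

\smallskip\noindent\emph{Step 3: integration.}
We use the following fact. Suppose that $\Phi$ is locally integrable and bounded above on $U$, and that $\Delta\Phi\ge\mu_1-\mu_2$ for positive measures $\mu_1,\mu_2$ with $\mu_2(U)<\infty$. Then $\mu_1(U)\le\mu_2(U)$. Indeed, near a puncture, the sum of $\Phi$ and a logarithmic potential of $\mu_2$ is subharmonic and bounded above, so it extends as a subharmonic function. Thus the inequality persists on the compactification of $U$, where $\Delta\Phi$ has total mass zero.

Put $\tau=(T/S)^{\delta_0}$, so that $1/S\le\tau\le1/2$, and let
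\[
\beta(s)=\bigl(\min(1,(Te^{-s})^{\delta_0})-\tau\bigr)_+ .
\]
Then $\beta\ge1/2$ for $s\le\log T$, and $\beta=0$ for $s\ge\log S$. In between, $-\beta'=\delta_0(\beta+\tau)$. Let $\Phi=-\int_\psi^\infty\beta(s)\,\dd s$ on $\{v<S\}$, and $\Phi=0$ elsewhere. Then $\Phi\le0$, and $\Delta\Phi=\beta(\psi)\Delta\psi+\beta'(\psi)|\dd\psi|^2$. By \eqref{eq:Y} and the convexity of $\lambda$, we have $\Delta\psi\ge\mu-2\cdot\mathbf 1_{Y\ge Y_0}\omega$. Using \eqref{eq:shallow}, we get
\[
\Delta\Phi\ge\tfrac12\beta(\psi)\mu-\Bigl(2\cdot\mathbf 1_{Y\ge Y_0}\,\omega+\tau\omega+\mathbf 1_{\Omega\cap\{Y>Y_0\}}|\dd\psi|^2\Bigr).
\]
By Lemma~\ref{lem:cusparea} and \eqref{eq:deep}, the measure in parentheses has mass at most $C\tau M$. The fact above gives $\int\beta(\psi)\,\dd\mu\le C\tau M$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}

We use two large constants depending only on $n$. The first, $A_1$, will be chosen in Step 3. The second, $A$, is chosen in Step 2 in terms of $A_1$.

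\smallskip\noindent\emph{Step 1: a stable scale.}
Let $T_0$ and $E_0$ be as in Corollary~\ref{cor:short}(a), and put $T_{k+1}=T_k^A$. For $z$ over $E_0$, the full subalgebras $\fb(z,T_k)$ increase with $k$ and have dimension at most $3n$. So there are $k<3n$ and a Borel set $E\subset E_0$ with $\omega(f^{-1}E)\ge M/(12n)$, such that
\[
\fb_z:=\fb(z,T_k)=\fb(z,T_{k+1})\qquad\text{for all }z\text{ over }E .
\]
If some $\fb_z$ equals $\fg$, then Lemma~\ref{lem:complexity}(a) gives $D(\Gamma)\le T_k^C$. This is a power of $d$ with exponent bounded in terms of $n$, so the theorem is proved in this case. We assume from now on that all $\fb_z$ are proper, and we derive a contradiction.

Let $\cB$ be the set of all $\Gamma$-conjugates of the $\fb_z$. Put
\[
\theta=1/(12n^3),\qquad \kappa=\sqrt{\epsilon\theta}/2,\qquad Y_1=4e^{1/\kappa}.
\]
By Lemma~\ref{lem:complexity}(a) and \eqref{eq:uj}, there is $T=T_k^C$ such that $D(\fb_z)\le T$, and such that $u_{\fb_z}\le T$ on the closed ball of radius $1/\kappa$ around $z$. On this ball $Y\le Y_1$. Put $S=T_k^{A_1}$ and $Y_0=S^{C_2}$. For $A_1$ large we have $(T/S)^{\delta_0}\le1/2$ and $Y_0\ge Y_1$.

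\smallskip\noindent\emph{Step 2: the sets $I_\fb$ are disjoint.}
Every $\fb_i\in\cB$ has the form $\fb(z_i,T_k)=\fb(z_i,T_{k+1})$ for a point $z_i$ with $Y(z_i)\le4$. Suppose that $z'\in I_{\fb_1}\cap I_{\fb_2}$. By \eqref{eq:island} and Lemma~\ref{lem:complexity}(c), both algebras are spanned by elements of $\fs$ of norm at most $S^C$ at $\hat z'$. By Lemma~\ref{lem:complexity}(a), the algebra $\fb'$ which they generate has $D(\fb')\le S^C$.

At the point $z_1$ we have $u_{\fb'}\le u_{\fb_1}\le T$ and $Y\le4$. So, by Lemma~\ref{lem:complexity}(c) again, $\fb'$ is spanned by elements of $\fs$ of norm at most $S^C$ at $z_1$. We choose $A$ so that this bound is at most $T_{k+1}$. Then $\fb'\subset\fb(z_1,T_{k+1})=\fb_1$. By symmetry $\fb_1=\fb_2$. Proposition~\ref{prop:flux} now gives
\begin{equation}\label{eq:upper}
m:=\mu\{v\le T\}\le C(T/S)^{\delta_0}M .
\end{equation}

\smallskip\noindent\emph{Step 3: a lower bound for $m$.}
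Let $\chi=(1-\kappa\dist(\cdot,E))_+$. It is supported in $\{v\le T\}\cap\{Y\le Y_1\}$. Since $\sum_jp_j=1$ and there are fewer than $n^2$ pairs, for some $j=\{\sigma,\sigma'\}$ the function $\phi=\chi\sqrt{p_j}$ satisfies $\int\phi^2\omega\ge\theta M$. By \eqref{eq:mu},
\[
\int|\dd\phi|^2\le2\kappa^2M+\frac m2=\frac{\epsilon\theta M+m}2,\qquad
\int\phi^2\omega_\sigma\le m .
\]
If $m\le\epsilon\theta M$, then $\phi$ satisfies \eqref{eq:flat}, and Corollary~\ref{cor:short}(b) gives $m\ge d^{-C}M$. So in all cases $m\ge d^{-C}M$, with $C$ independent of $A_1$ and $A$. Since $T_k\ge d\ge2$, this contradicts \eqref{eq:upper} when $A_1$ is large. \qed

\section{Growth of gonality with the covolume}\label{sec:global}

\subsection{From the discriminant to the index}

Let $D_K$ be the discriminant of $K$ and $\fd$ that of $Q$. Let $H$ be the closure of $\Gamma^1$ in $\widehat\cM^1=\prod_p\cM_p^1$. The next proposition is a form, uniform in $K$, of the approximation principle of \cite{FL} in rank one.

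\begin{prop}\label{prop:index}
Put $a=30D(\Gamma)$. Then $a\cM^0\subset\fs$, and both $D_K\Nm\fd$ and $[\widehat\cM^1:H]$ are at most $a^C$.
\end{prop}

\begin{proof}
The discriminant of $\cM$ has absolute value $D_K^4(\Nm\fd)^2$, and $2\cM\subset\cO_K\oplus\cM^0\subset\cM$. Hence $|\disc\cM^0|=2^bD_K^3(\Nm\fd)^2$ with $b\ge-n$. Since $D(\Gamma)=[\cM^0:\fs]^2|\disc\cM^0|$, the first two assertions follow. We also see that a prime $p\nmid a$ is at least $7$, is unramified in $K$ and in $Q$, and satisfies $\fs_p=\cM_p^0$.

Let $H'$ be the kernel of the reduction of $H$ modulo $a^2$, and let $m=[H:H']\le a^{8n}$.

\smallskip\noindent\emph{Step 1: primes not dividing $a$.}
For such $p$, the elements $\ell(g)$, $g\in H$, generate $\prod_{\fp|p}\mathfrak{sl}_2(\bF_\fp)$ as a Lie algebra over $\bF_p$. We apply Dickson's classification \cite[Theorems~6.25 and~6.26]{Suzuki} to the image of $H$ in $\PSL_2(\bF_\fp)$. If it were of Borel, cyclic or dihedral type, or isomorphic to $A_4$, $S_4$ or $A_5$, the $\ell(g)$ would generate a solvable algebra. If it were of subfield type, the $\ell(g)$ would lie in a conjugate of $\mathfrak{sl}_2$ over a proper subfield. So the image is all of $\PSL_2(\bF_\fp)$.

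Suppose that $H$ does not surject onto the product of two of these simple groups. By Goursat's lemma its image is the graph of an isomorphism. The two primes then lie over the same $p$, and the isomorphism is the composite of a field isomorphism and a conjugation. So the $\ell(g)$ lie in the graph of an isomorphism of Lie algebras, which is impossible. Thus $H$ surjects onto the product of any two of the simple groups, and hence onto $\prod_{\fp\nmid a}\PSL_2(\bF_\fp)$.

The same holds for $H'$. Indeed, by Dickson's classification, each non-abelian composition factor of $H/H'$ is $A_5$ or a group $\PSL_2$ in a characteristic dividing $a$.

For $p\ge5$ and $\fp$ unramified, no proper closed subgroup of $\SL_2(\cO_\fp)$ surjects onto $\PSL_2(\bF_\fp)$, see \cite[Theorem~2.1]{Ribet}. So the kernels of these maps lie in the Frattini subgroup of the perfect group $\mathbf S=\prod_{p\nmid a}\cM_p^1$, and $H'$ surjects onto $\mathbf S$.

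The projection of $H'$ to $\prod_{p|a}\cM_p^1$ is pronilpotent, so it is a product of pro-$p$ groups $H_p'$. The intersection of the derived series of $H'$ projects trivially to this product, and it still surjects onto $\mathbf S$. Therefore
\[
H'=\mathbf S\times\prod_{p|a}H'_p .
\]

Now fix $p\mid a$, and let $q$ be the largest power of $p$ dividing $am$. It remains to show that $H_p'$ contains $\cM_p^1\cap(1+q^C\cM_p)$.

For $\fp\mid p$, choose anticommuting elements $e_1,e_2\in\cM_\fp^0$ such that $e_1^2$ is a unit of $\cO_\fp$ and $e_2^2$ is a unit or a uniformizer. Put $e_3=e_1e_2$. Then $e_3\notin p\cM_\fp$. Every $x\in\cM_\fp^0$ can be written
\begin{equation}\label{eq:basis}
x=\sum_i\frac{\trd(e_ix)}{2e_i^2}\,e_i,\qquad\text{so that}\qquad 2p\cM_\fp^0\subset\sum_i\cO_\fp e_i .
\end{equation}

\smallskip\noindent\emph{Step 2: for each $\fp\mid p$, some $h\in H_p'$ has $h_\fp\not\equiv1\pmod{q^5}$.}
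Suppose the contrary. Choosing coset representatives, we get a map $\rho:H/H'\to\cM_\fp^*$ which is multiplicative modulo $q^5$. We correct it by the usual averaging argument. If $\rho(gh)=(1+c(g,h))\rho(g)\rho(h)$ with $c\equiv0\pmod{q^i}$, put
\[
\rho'(g)=\Bigl(1+\frac1m\sum_hc(g,h)\Bigr)\rho(g).
\]
By associativity $c$ is a $2$-cocycle modulo $q^{2i}$. It follows that $\rho'\equiv\rho\pmod{q^{i-1}}$, and that $\rho'$ is multiplicative modulo $q^{2i-2}$. Iterating, we get a homomorphism congruent to $\rho$ modulo $q^4$.

Its image is a finite group of $2\times2$ matrices in characteristic zero. The projective image is therefore cyclic, dihedral, $A_4$, $S_4$ or $A_5$, and in each case the $60$th powers commute. Thus the $\fp$-component of $[\fs,\fs]$ lies in $q^4\cM_\fp$. But $[ae_1,ae_2]=2a^2e_3\notin q^4\cM_\fp$, a contradiction.

\smallskip\noindent\emph{Step 3: conclusion.}
Let $\fl\subset\cM_p^0$ be the $\bZ_p$-span of $\log H_p'$. It is stable under conjugation by $H$. For $g$ of reduced norm one we have $gxg^{-1}-g^{-1}xg=[g^2,x]$. Applying this to $30$th powers, we get $[\fs,\fl]\subset\fl$. In particular $[a\cM_\fp^0,\fl]\subset\fl$ for each $\fp\mid p$.

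Let $x=\log h$ with $h$ as in Step 2. By \eqref{eq:basis} there is $i$ such that $\trd(e_ix)$ divides $q^7$ in $\cO_\fp$. For $i'\ne i$ and $t\in\cO_\fp$,
\[
[ate_i,[ae_{i'},x]]=-2a^2t\,\trd(e_ix)\,e_{i'} .
\]
So $\fl$ contains $q^C\cO_\fp e_{i'}$ for both indices $i'\ne i$. One more bracket gives the same for $e_i$. By \eqref{eq:basis} we conclude that $\fl\supset p^k\cM_p^0$, with $p^k=q^C$.

Finally, let $g\in\cM_p^1$ satisfy $g\equiv1\pmod{p^s}$ with $s\ge2k+2$. We can write $\log g=\sum t_i\log h_i$ with $h_i\in H_p'$ and $t_i\in p^{s-k}\bZ_p$. Then $g\equiv\prod h_i^{t_i}\pmod{p^{s+1}}$. Iterating this and using that $H_p'$ is closed, we get $g\in H_p'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}

If $\Gamma$ is a congruence lattice, then $\Gamma^1=H\cap\cM^1$, so $[\cM^1:\Gamma^1]\le[\widehat\cM^1:H]$. By the volume formula \cite[\S7.3]{Borel}, the covolume of $\cM^1$ is at most $CD_K^{3/2}\zeta_K(2)\Nm\fd$. Proposition~\ref{prop:index} therefore gives $\vol(\Gamma)\le(30D(\Gamma))^C$. The first assertion follows from Theorem~\ref{thmC}. We choose $c$ and $\delta$ valid for all degrees at most $n$.

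For the second assertion, let $\widetilde Z$ be an irreducible component of the preimage of $Z$ in $\cH$. Let $\fb$ be the smallest $\bQ$-subalgebra of $\fg$ with $J_z\in\fb_\bR$ for all $z\in\widetilde Z$. Some coordinate $z_\sigma$ is non-constant on $\widetilde Z$, and the complex structures attached to two distinct points of $\bH$ generate $\mathfrak{sl}_2(\bR)$. So $\fb$ is full.

Let $B/F$ be its quaternion algebra. Then $\cZ_\fb$ is the product of half-planes attached to $B$. The group $\Gamma_\fb$ acts $F$-linearly on $\fb$, so it is a subgroup of $B_+^*/F^*$. It preserves $\fb\cap\fs$ and contains the image of $\Gamma^1\cap B^1$. Hence it is a congruence lattice for $B$.

The stabilizer of $\widetilde Z$ in $\Gamma$ preserves $\fb$. So the image of $\widetilde Z$ in $X_{\Gamma_\fb}$ is birational to $Z$. It is generic there, by the minimality of $\fb$. Now apply the first assertion to $\Gamma_\fb$. \qed

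\subsection{Proof of Theorem~\ref{thmB}}

Spread $A$ out to an abelian scheme over an open subset of the curve, and let $L$ be the first homology lattice of a fibre. Then $L_\bQ\simeq K^2$ and $\mathcal L=\cO_KL$. A polarization gives a $K$-valued alternating form on $L_\bQ$. So the monodromy group $\Pi$ lies in $\cM^1$, where $\cM=\End_{\cO_K}(\mathcal L)$. The Galois image is the closure $\overline\Pi$ of $\Pi$ in $\widehat\cM^1$.

For $s\ge1$, let $\Gamma_s$ be the congruence lattice with $\Gamma_s^1=\pm\Pi\cdot\cM^1(s)$, where $\cM^1(s)$ is the principal congruence subgroup of level $s$. The period map to $X_{\Gamma_s}$ is algebraic and non-constant. The closure of its image is a curve of gonality at most $d$.

This curve is generic. Otherwise a lift of it would lie in $\cZ_\fb$ for some full $\fb\ne\fg$. The commutant of $\fb$ in $\End_\bQ(L_\bQ)$ is strictly larger than $K$, and it commutes with $J_z$ for all $z\in\cZ_\fb$. It would act on all fibres, and so give further endomorphisms of $A_{\bar k}$.

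By Theorem~\ref{thmC}, the integers $a_s=30D(\Gamma_s)$ are at most $(2d)^C$, uniformly in $s$. Proposition~\ref{prop:index} bounds $D_K$. It also bounds the index of the image of $\pm\Pi$ in $\widehat\cM^1$ modulo $s$, for every $s$. This bounds the index of $\overline\Pi$.

Write $\mathcal L$ as a sum of two ideals, and let $e=\operatorname{diag}(1,-1)\in\cM^0$. If $s$ is sufficiently divisible, $\Gamma_s^1$ preserves $L$, and so does its Lie lattice $\fs\supset a_s\cM^0$. For $t\in\cO_K$, the product $(a_ste)(a_se)=a_s^2t$ then preserves $L$. So $a_s^2\cO_K\subset\End(A)$, which bounds the discriminant of $\End(A)$.

Finally, a point of $A(k)_{\rm tors}$ is an element $P\in L_\bQ/L$ fixed by $\Pi$. For $s$ sufficiently divisible, $\Gamma_s^1$ fixes $P$ up to sign. Then $\fs$ kills $P$, and so does $(a_se)^2=a_s^2$. Thus every element of $A(k)_{\rm tors}\subset(\bQ/\bZ)^{2n}$ has order at most $(2d)^C$, which bounds the order of this group. \qed

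\appendix
\section{Minimal models of Hilbert modular surfaces}

\begin{proof}[Proof of Theorem~\ref{thmD}]
All the lattices considered are congruence lattices by \cite{Serre}. By Borel's finiteness theorem \cite[Theorem~8.2]{Borel}, all but finitely many conjugacy classes satisfy $c\,\vol(\Gamma)^\delta>2$, where $c$ and $\delta$ are the constants of Theorem~\ref{thmA} for $n=2$. Assume that this inequality holds.

A curve of genus at most one has gonality at most two. If it is not a resolution curve, it is birational to a curve on $X_\Gamma$, and by Theorem~\ref{thmA} that curve is not generic. So it is a Hirzebruch--Zagier curve.

In particular $\widetilde X_\Gamma$ contains only countably many rational curves, so it is not ruled. It therefore has a unique minimal model. Every curve contracted by the morphism to this model is rational, hence of one of the two kinds.
\end{proof}

\end{document}
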